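\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\kb}{\bar k}
\newcommand{\Ex}{\mathbb E}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\cd}{cd}

\title[Galois groups over $\F_q(t)$ and solvable kernels]{Galois groups over $\F_q(t)$ are closed under extensions with solvable kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\F_q$ be any finite field. We prove that if a finite group $G$ is a Galois group over $\F_q(t)$, then so is every extension of $G$ with finite solvable kernel, split or not. The same holds for regular Galois groups. This reduces the inverse Galois problem over $\F_q(t)$ to groups with trivial solvable radical. We show more precisely that the obstruction to any finite embedding problem over $\F_q(t)$ disappears after a suitable polynomial substitution $t=\varphi(u)$. The substitution is built from exceptional polynomials, using a sieve and the sum-product theorem.
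\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Our main result is the following closure property.

\begin{theorem}\label{thm:intro}
Let $q$ be a prime power and let
\[ 1\to A\to E\to G\to 1 \]
be an exact sequence of finite groups with $A$ solvable. If $G$ is a Galois group over $\F_q(t)$, then so is $E$. If $G$ is the group of a regular Galois extension of $\F_q(t)$, then so is $E$.
\end{theorem}

Here an extension of $\F_q(t)$ is \emph{regular} if $\F_q$ is algebraically closed in it. The theorem covers all central extensions and all Frattini covers of $G$, with no condition relating $q$ to $G$ or $A$. In particular, a smallest counterexample to the inverse Galois problem over $\F_q(t)$, or to its regular version, has no non-trivial abelian normal subgroup. We do not settle the problem for such groups.

We deduce Theorem \ref{thm:intro} from a statement on embedding problems. Write $k=\F_q$ and $K=k(t)$, and let $\Gal_K$ be the absolute Galois group.

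\begin{definition}
An \emph{embedding problem} over $K$ is a pair of surjective homomorphisms $\rho\colon\Gal_K\to G$ and $\pi\colon E\to G$, with $E$ finite and $\rho$ continuous. A \emph{weak solution} over a separable algebraic extension $K'/K$ is a continuous homomorphism $\psi\colon\Gal_{K'}\to E$ such that $\pi\circ\psi=\rho|_{\Gal_{K'}}$. It is \emph{proper} if it is surjective. Its \emph{solution field} is the fixed field of $\ker\psi$.

A \emph{substitution} of $k(t)$ is an extension $k(u)/k(t)$ given by $t=\varphi(u)$, where $\varphi\in k[T]$ has non-zero derivative.
\end{definition}

Embedding problems over $K$ can be unsolvable even when the kernel has order two. For example, if $q\equiv3\bmod 4$, then $k(\sqrt t)$ lies in no cyclic quartic extension of $K$. Such an extension would be totally and tamely ramified at $t=0$, which requires $\sqrt{-1}\in k$. A substitution removes all obstructions.

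\begin{theorem}\label{thm:embedding}
Let $(\rho,\pi)$ be an embedding problem over $K=k(t)$, and let $L$ be the fixed field of $\ker\rho$.
\begin{enumerate}
\item There is a substitution $K'/K$, linearly disjoint from $L\kb/K$, over which the problem has a weak solution.
\item If $\ker\pi$ is solvable, then $K'$ and the solution can be chosen so that the solution is proper and its solution field has the same constant field as $L$.
\end{enumerate}
\end{theorem}

Since $K'$ is isomorphic to $K$ over $k$, part (2) implies Theorem \ref{thm:intro}.

\subsection{Overview of the proof}

Table \ref{table} lists earlier cases of the first assertion of Theorem \ref{thm:intro}. The case $G=1$ is Shafarevich's theorem for global fields \cite[Theorem 9.6.1]{NSW}. It rests on the solvability of split embedding problems with nilpotent kernel \cite[Theorem 9.6.6]{NSW}. Kernels whose order is a power of the characteristic $p$ cause no obstruction; see \cite{Tan}. By work of Fried--V\"olklein \cite{FV} and Pop \cite{Pop}, a given finite group has a regular realization over $\F_q(t)$ for all large $q$, with a threshold depending on the whole group. See \cite{Debes} for a recent survey of the Hurwitz space approach.

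\begin{table}[ht]
\begin{tabular}{l|l|l}
extension & constant field & reference\\ \hline
$G=1$ & any $q$ & \cite{NSW}\\
split, $A$ nilpotent & any $q$ & \cite{NSW}\\
$A$ a $p$-group & any $q$ & \cite{Tan}\\
arbitrary & $q$ large in terms of $E$ & \cite{FV}, \cite{Pop}\\
$A$ solvable & any $q$ & this article\\ \hline
\end{tabular}
\medskip
\caption{Realizing $E$ over $\F_q(t)$ when $G$ is realized}\label{table}
\end{table}

The closest earlier work concerns kernels of order two, where the obstruction is a class in $\Br(K)[2]$. Mestre \cite{Mestre94} killed such classes by a change of variable to realize certain double covers over $\mathbb Q(t)$. Over finite fields this is tied to a question of Yanchevski\u{\i} on conic bundles; see \cite[\S1]{Boughattas}. For odd $q$, Mestre \cite{Mestre96} found a change of variable when $q$ is large compared with the degree of the ramification locus of the class. Boughattas \cite{Boughattas} used towers of quadratic maps to treat a locus consisting of rational points, one point of degree at most two and one point of odd degree. An induction on a solvable kernel needs more, since the ramification locus grows at each step while $q$ stays fixed.

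What we need is a polynomial all of whose points above a given finite set have residue degree divisible by a given integer. This is Theorem \ref{thm:degrees}. The main case is that of a prime $\ell\ne p$, where the polynomial is a composite $g\circ\sigma\circ w$ with the following factors.
\begin{itemize}
\item The polynomial $g$ comes from a sieve (\S\ref{sec:sieve}). It replaces the given set by boundedly many closed points of very large degree.
\item The polynomial $w$ takes only a small proportion of all values in each of their residue fields (\S\ref{sec:few}). Above a value that it omits, all residue degrees are divisible by $\ell$.
\item The polynomial $\sigma$ moves the image of $w$ away from our points. It is a composite of exceptional polynomials, chosen so that the additional preimages it creates have residue degree divisible by $\ell$.
\end{itemize}
The main point is that there are enough choices of $\sigma$. They act transitively on all but $q^{o(e)}$ of the elements of degree $e$ (Proposition \ref{prop:orbit}), and we prove this with the sum-product theorem. The sieve can avoid an exceptional set this small.

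In \S\ref{sec:end} we iterate the construction to obtain an infinite tower of substitutions whose union has cohomological dimension at most one. Theorem \ref{thm:embedding} then follows by classical arguments.

\subsection*{Notation}
The field $k=\F_q$ has characteristic $p$ and algebraic closure $\kb$. We write $k_e\subset\kb$ for its extension of degree $e$, and $Q=q^e$ when $e$ is understood. For $x\in\kb$ put $\Fr(x)=x^q$ and $\deg x=[k(x):k]$. We regard $\kb$ as a $k[X]$-module with $X$ acting as $\Fr$. Thus $h=\sum h_iX^i$ acts as the additive polynomial $\sum h_iT^{q^i}$. By the normal basis theorem, $k_e\cong k[X]/(X^e-1)$ as a module. The $\ell$-adic valuation is $v_\ell$, Euler's function is $\phi$, and $\mu_n$ is the group of $n$-th roots of unity.

\section{Choice of a monoid of polynomials}\label{sec:monoid}

This section supplies the factors $\sigma$ and $w$. Throughout it we fix a prime $\ell\neq p$ and an integer $a\ge0$.

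\subsection{Exceptional polynomials}

Call a positive integer $e$ \emph{admissible} if $v_\ell(e)\le a$. Let $k^{(a)}$ be the union of the fields $k_e$ with $e$ admissible. It is a subfield of $\kb$.

\begin{definition}
Let $\Gamma$ be the set of polynomials in $k[T]$ which are injective on $k^{(a)}$.
\end{definition}

This is a monoid under composition. An element $\sigma\in\Gamma$ is injective on $k^{(a)}$ and commutes with $\Fr$, so
\begin{equation}\label{eq:degree}
\deg\sigma(x)=\deg x\qquad(x\in k^{(a)}).
\end{equation}
For admissible $e$, the maps of $k_e$ induced by $\Gamma$ form a submonoid of a finite symmetric group, hence a group. We may therefore speak of $\Gamma$-orbits in $k_e$.

Let $N=N_e$ be the largest divisor of $Q-1$ prime to $\ell$. For admissible $e$ we have
\[ v_\ell(Q-1)\le v_\ell\bigl(q^{2(\ell-1)e}-1\bigr)\le v_\ell\bigl(q^{2(\ell-1)}-1\bigr)+a. \]
Hence $(Q-1)/N$ is bounded independently of $e$.

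\begin{lemma}\label{lem:moves}
Let $e$ be admissible. The following permutations of $k_e$ are induced by elements of $\Gamma$:
\begin{enumerate}
\item $x\mapsto x+1$;
\item $x\mapsto h(\Fr)x$, for $h\in k[X]$ prime to $X^e-1$;
\item $x\mapsto x^r$, for $r\ge1$ prime to $N$ with $r\equiv1\bmod (Q-1)/N$.
\end{enumerate}
Moreover, $T^r\in\Gamma$ for infinitely many primes $r$.
\end{lemma}

\begin{proof}
Assertion (1) is clear.

For (2), choose $b$ with $\ell^{a+2}\mid q^b-1$ and a generator $\gamma$ of $k_b^*$. The norm map
\[ \bigl(k_b[X]/(X^e-1)\bigr)^*\to\bigl(k[X]/(X^e-1)\bigr)^* \]
is surjective. Indeed, it is surjective modulo the nilradical, and one lifts along the powers of the nilradical using the surjectivity of the trace. Let $h_1$ have norm $h$. By Dirichlet's theorem in $k_b[X]$ \cite[Chapter 4]{Rosen}, there is a monic irreducible $P\in k_b[X]$ with $P\equiv h_1\bmod (X^e-1)$ and $P(0)=\gamma$. Its norm $\tilde h\in k[X]$ acts on $k_e$ as $h$ does.

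If $\theta$ is a root of $P$, then its norm to $k_b$ is $\pm\gamma$, and this is a power of $\theta$. So every root of $\tilde h$ has multiplicative order divisible by $\ell^{a+2}$. It follows that $\tilde h$ is prime to $X^j-1$ for every admissible $j$. Hence $\tilde h(\Fr)$ is injective on $k^{(a)}$.

For (3), write $q=p^f$ and choose $b>\max\{a+v_\ell(f),\,v_\ell(Q-1)\}$. The prime $p$ is unramified in $C=\mathbb Q(\mu_{N\ell^b})$, so $T^\ell-p$ is irreducible over $C$ by Eisenstein's criterion. Hence $\Gal(C(p^{1/\ell})/\mathbb Q)$ has an element which acts as the $r$-th power on $\mu_N$, acts trivially on $\mu_{\ell^b}$, and fixes no root of $T^\ell-p$. By Chebotarev's theorem there are infinitely many primes $s$ such that
\[ s\equiv r\bmod N,\qquad s\equiv1\bmod\ell^b,\qquad p\text{ is not an $\ell$-th power modulo }s. \]
For such $s$, the order of $p$ modulo $s$ is divisible by $\ell^b$, so that of $q$ is divisible by $\ell^{a+1}$. Thus $k^{(a)}$ contains no primitive $s$-th root of unity, and $T^s\in\Gamma$. Since $s\equiv r\bmod (Q-1)$, this proves (3) and the last assertion.
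\end{proof}

\subsection{The large orbit}

By Lemma \ref{lem:moves}(3), the elements of $k_e^*$ of order exactly $N$ all lie in one $\Gamma$-orbit. We denote it by $\mathcal O_e$.

\begin{proposition}\label{prop:orbit}
Let $0<\varepsilon<1$. If $e$ is admissible and sufficiently large, then at most $Q^\varepsilon$ elements of degree $e$ lie outside $\mathcal O_e$. In particular $|\mathcal O_e|\ge Q/2$ for all large admissible $e$.
\end{proposition}

We use the sum-product theorem in the following form.

\begin{theorem}[{Bourgain--Katz--Tao \cite[Theorem 4.3]{BKT}; see also \cite[\S2.8]{TV}}]\label{thm:BKT}
Let $0<\delta<1$ and let $S\subset\F_Q$ have more than $Q^\delta$ elements. Suppose that $|S+S|\le\Lambda|S|$ and $|S\cdot S|\le\Lambda|S|$, where $\Lambda$ exceeds a suitable constant. Then there are a subfield $F\subset\F_Q$ and $\xi\in\F_Q^*$ such that
\[ |F|\le\Lambda^{C(\delta)}|S|,\qquad |S\setminus\xi F|\le\Lambda^{C(\delta)}. \]
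\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:orbit}]
Write $U\lesssim U'$ if $U\le Q^{o(1)}U'$ as $e\to\infty$, where the $o(1)$ depends only on $q,\ell,a,\varepsilon$. By the divisor bounds in $\mathbb Z$ and $k[X]$, the number of subgroups of $k_e^*$ and the number of $k[X]$-submodules of $k_e$ are $\lesssim1$. Every submodule $V$ is cyclic, and the number $\Phi(V)$ of its generators satisfies $|V|\lesssim\Phi(V)$.

For $y\in k_e^*$, let $V(y)$ be the submodule and $H(y)$ the multiplicative subgroup generated by $y$. Let $\mathcal O$ be the orbit of $y$. By Lemma \ref{lem:moves}(2), it contains all generators of $V(y)$. By Lemma \ref{lem:moves}(3), it contains at least $\phi(\gcd(|H(y)|,N))$ elements. As $(Q-1)/N$ is bounded, we obtain
\begin{equation}\label{eq:VH}
|V(y)|\lesssim|\mathcal O|,\qquad|H(y)|\lesssim|\mathcal O|\qquad(y\in\mathcal O).
\end{equation}
The orbits of size at most $Q^{\varepsilon/2}$ are therefore covered by submodules of size $\lesssim Q^{\varepsilon/2}$. Together they have at most $Q^\varepsilon$ elements. It remains to show that an orbit $\mathcal O$ of elements of degree $e$ with $|\mathcal O|>Q^{\varepsilon/2}$ equals $\mathcal O_e$.

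\emph{Step 1: some $y\in\mathcal O$ satisfies $Q\lesssim|V(y)|$.}
Note that $\mathcal O+1=\mathcal O$ and $0\notin\mathcal O$. By the pigeonhole principle there is $S\subset\mathcal O$ with $|\mathcal O|\lesssim|S|$ on which the triple $(V(y),H(y),H(y+1))$ takes a constant value $(V,H,H')$. By \eqref{eq:VH}, each of $V,H,H'$ has size $\lesssim|S|$. Hence the sumsets and product sets of both $S$ and $S+1$ have size $\lesssim|S|$.

Apply Theorem \ref{thm:BKT} to these two sets, with $\delta=\varepsilon/3$. We get subfields $F,F'$ of size $\lesssim|S|$ and elements $\xi,\xi'\in k_e^*$ such that
\[ S'=\{y\in S\mid y\in\xi F,\ y+1\in\xi'F'\} \]
has at least $|S|/2$ elements. Since $|S|>Q^{\varepsilon/3}$, for large $e$ we have
\begin{equation}\label{eq:square}
|S'|^2>\max\{|F|,|F'|,|V|\}.
\end{equation}

Fix $y_0\in S'$ and a non-zero $\theta\in S'-y_0$. Then $\xi F=\theta F$ and $\xi'F'=\theta F'$, so $S'-y_0\subset\theta(F\cap F')$. A proper extension of the field $F\cap F'$ thus has at least $|S'|^2$ elements, and \eqref{eq:square} forces $F=F'$. Now $y_0$ and $y_0+1$ both lie in $\theta F$. Hence $1\in\theta F$, so $\theta F=F$ and $S'\subset F$.

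If there were $\lambda\in k\setminus F$, the subset $S'+\lambda S'$ of $V$ would have $|S'|^2$ elements, contrary to \eqref{eq:square}. So $F\supset k(y_0)=k_e$. This gives $Q=|F|\lesssim|S|\le|V|$.

\emph{Step 2: some generator of $V$ has multiplicative order $N$.}
We count as in the primitive normal basis theorem \cite{LS}. The sum of a non-trivial additive character over a subgroup $H_0\subset k_e^*$ is an average of Gauss sums, so its absolute value is at most $\sqrt Q$. Expanding the indicator function of an additive subgroup $W\subset k_e$ in characters, we get
\[ \Bigl|\,|W\cap H_0|-\frac{|W||H_0|}{Q}\Bigr|\le\sqrt Q. \]
Now use M\"obius inversion over the submodules of $V$ and the subgroups of $\mu_N$. The number of generators of $V$ of order $N$ is
\[ \frac{\Phi(V)\phi(N)}{Q}+O\bigl(Q^{1/2+o(1)}\bigr). \]
The main term is $Q^{1-o(1)}$ by Step 1, so such a generator exists. It lies in both $\mathcal O$ and $\mathcal O_e$.
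\end{proof}

\subsection{A polynomial with few values}\label{sec:few}

Iterating a non-injective polynomial is known to shrink its image in many situations; see for example \cite{HB}. We need a version in which the coefficients stay in $k$. Inserting elements of $\Gamma$ between the iterations makes the monodromy easy to compute.

\begin{proposition}\label{prop:few}
For every $\eta>0$ there is a composite $w$ of copies of $T^\ell$ and elements of $\Gamma$ such that $|w(k_e)|\le\eta Q$ for all sufficiently large admissible $e$ with $\mu_\ell\subset k_e$.
\end{proposition}

We recall Chebotarev's theorem for curves \cite[Chapter 6]{FJ}. Let $C$ be a smooth geometrically irreducible curve over $k_e$, and take a finite quotient of $\pi_1(C)$. Let $\mathcal G$ be the image of the geometric fundamental group. The Frobenius classes of the points of $C(k_e)$ lie in one coset $\gamma\mathcal G$. If $\Sigma\subset\gamma\mathcal G$ is stable under conjugation, then the number of points with Frobenius class in $\Sigma$ is $Q|\Sigma|/|\mathcal G|+O(\sqrt Q)$. The constant depends only on the cover over $\kb$.

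Call $w\in k[T]$ \emph{tame} if $w'\ne0$ and the Galois group of $w(T)-x$ over $\kb(x)$ has order prime to $p$. Fix a primitive $\ell$-th root of unity $\zeta\in\kb$.

\begin{lemma}\label{lem:independent}
Let $w$ be tame and let $r$ be a sufficiently large prime. If $\zeta\in k_e$ and $I=w(k_e)$, then
\[ \bigl|\{(x,x')\in I^2\mid x^r+1=\zeta(x'^r+1)\}\bigr|=\frac{|I|^2}{Q}+O_{w,r}(\sqrt Q). \]
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the Galois group of $w(T)-x$ over $\kb(x)$, and let $B\subset\kb$ be the set of critical values of $w$. Take $r>|B|$ with $r\nmid p|\mathcal G|$. The affine curve
\[ Z\colon\quad x^r-\zeta x'^r=\zeta-1 \]
is smooth and geometrically irreducible. Its two projections to $\mathbb A^1$ have degree $r$ and ramification indices $1$ or $r$. Let $M/\kb(x)$ and $M'/\kb(x')$ be the splitting fields of $w(T)-x$ and $w(T)-x'$. Since $r\nmid|\mathcal G|$, both $M\kb(Z)$ and $M'\kb(Z)$ have group $\mathcal G$ over $\kb(Z)$.

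We claim that these two extensions of $\kb(Z)$ are linearly disjoint. Otherwise there are non-trivial Galois subextensions $M_1$ of $M/\kb(x)$ and $M_1'$ of $M'/\kb(x')$ with $M_1\kb(Z)=M_1'\kb(Z)$. Let $B_1,B_1'\subset B$ be their sets of finite branch points. These sets are non-empty, because $\mathbb A^1_{\kb}$ has no non-trivial connected \'etale Galois cover of degree prime to $p$. As $r\nmid|\mathcal G|$, a comparison of ramification at a point $(b,b')\in Z(\kb)$ gives
\[ b\in B_1\iff b'\in B_1'. \]
Take $b\in B_1$. If $b^r\ne\zeta-1$, there are $r$ points $(b,b')$ on $Z$, so $|B_1'|\ge r$. If $b^r=\zeta-1$, then $0\in B_1'$, and the $r$ points of $Z$ with $x'=0$ give $|B_1|\ge r$. Both cases contradict $r>|B|$, and the claim follows.

Put $U=\mathbb A^1\setminus B$, viewed over $k_e$. The group $\pi_1(U)$ permutes the roots of $w(T)-x$. A point of $U(k_e)$ lies in $I$ if and only if its Frobenius element fixes a root. Let $\delta$ be the proportion of elements with a fixed point in the Frobenius coset $\gamma\mathcal G$. Then $|I|=\delta Q+O(\sqrt Q)$.

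On $Z\cap(U\times U)$, the product of the two permutation representations has geometric image $\mathcal G\times\mathcal G$ by the claim. Its Frobenius coset is therefore $\gamma\mathcal G\times\gamma\mathcal G$. So the number of pairs in the statement is $\delta^2Q+O(\sqrt Q)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
Define
\[ w_0=T,\qquad w_{j+1}=(w_j^{r_j}+1)^\ell. \]
Here $r_j\neq p$ is a prime with $T^{r_j}\in\Gamma$, large enough for Lemma \ref{lem:independent} to apply to $w_j$. Each $w_j$ is tame, since the splitting field of $w_j(T)-x$ is obtained by successively extracting roots of order prime to $p$.

Let $e$ be admissible with $\zeta\in k_e$, and put $\delta_j=|w_j(k_e)|/Q$. The set $J=\{x^{r_j}+1\mid x\in w_j(k_e)\}$ has $\delta_jQ$ elements. Its image under $T^\ell$ has $\delta_{j+1}Q$ elements. By Lemma \ref{lem:independent},
\[ |J\cap\zeta J|=\delta_j^2Q+O_j(\sqrt Q). \]
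Suppose that a coset of $\mu_\ell$ in $k_e^*$ meets $J$ in $s\ge1$ points. It meets $J\cap\zeta J$ in at most $s$ points, and in none if $s=1$, so in at most $2(s-1)$ points. Summing over the cosets gives $|J\cap\zeta J|\le2(\delta_j-\delta_{j+1})Q+1$. Thus the sequence $\delta_j$ is non-increasing and
\[ \delta_{j+1}\le\delta_j-\tfrac12\delta_j^2+O_j(Q^{-1/2}). \]
Let $m=\lceil4/\eta^2\rceil$, and let $e$ be so large that the error terms for $j<m$ are at most $\eta^2/4$. If $\delta_m>\eta$, then $\delta_m\le1-m\eta^2/4\le0$, which is absurd. So $w=w_m$ has the required property.
\end{proof}

\section{The Brun--Hooley sieve}\label{sec:sieve}

The factor $g$ comes from a standard lower bound sieve. We include a proof, which follows the method of Ford and Halberstam \cite{FH}.

\begin{proposition}\label{prop:sieve}
Let $f\in k[T]$ have degree $\kappa\ge1$, and suppose that $f$ does not vanish on all of $k$. There are $c,C>0$ with the following property for all large $n$. Among the monic $g\in k[T]$ of degree $n$, the proportion for which every root of $f\circ g$ has degree greater than $cn$ is at least $n^{-C}$.
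\end{proposition}

\begin{proof}
For a monic irreducible $P\in k[T]$, let $\omega(P)$ be the proportion of elements of the field $k[T]/(P)$ that are roots of $f$. By hypothesis,
\[ \omega(P)\le\min\{\kappa q^{-\deg P},\,1-q^{-\deg P}\}\le\frac{\kappa}{\kappa+1}. \]
Let $\chi_P(g)$ be the indicator of $P\mid f(g)$, and let $\Ex$ denote the average over monic $g$ of degree $n$. By the Chinese remainder theorem,
\begin{equation}\label{eq:CRT}
\Ex(\chi_{P_1}\cdots\chi_{P_i})=\omega(P_1)\cdots\omega(P_i)
\end{equation}
whenever $P_1,\dots,P_i$ are distinct and have total degree at most $n$.

Set $v=e^{-\kappa(\kappa+1)}$, where here $e$ is the base of the natural logarithm. Put $s_j=2(j+j_0)$, with the integer $j_0\ge0$ so large that
\begin{equation}\label{eq:tail}
\sum_{j\ge1}\frac{\kappa^{s_j+1}}{(s_j+1)!}\le\frac v2.
\end{equation}
Let $c^{-1}=\sum_{j\ge1}(s_j+1)2^{1-j}$ and $J=\lfloor\log_2(cn)\rfloor+1$. Divide the primes of degree at most $cn$ into the blocks
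\[ \mathcal P_j=\{P\mid 2^{-j}cn<\deg P\le2^{1-j}cn\}\qquad(1\le j\le J). \]
There are at most $q^d/d$ primes of degree $d$, and $\sum_{y<d\le2y}1/d\le1$ for $y>0$. Using also $1-\omega(P)\ge\exp(-(\kappa+1)\omega(P))$, we find
\begin{equation}\label{eq:block}
\sum_{P\in\mathcal P_j}\omega(P)\le\kappa,\qquad\prod_{P\in\mathcal P_j}(1-\omega(P))\ge v.
\end{equation}

Let $S_{j,i}$ be the $i$-th elementary symmetric function of the $\chi_P$ with $P\in\mathcal P_j$. Put
\[ I_j=\prod_{P\in\mathcal P_j}(1-\chi_P),\qquad U_j=\sum_{i=0}^{s_j}(-1)^iS_{j,i}. \]
The Bonferroni inequalities say that $0\le I_j\le U_j\le I_j+S_{j,s_j+1}$. By telescoping,
\[ \prod_jI_j\ \ge\ \prod_jU_j-\sum_jS_{j,s_j+1}\prod_{i\ne j}U_i. \]
By the choice of $c$, each monomial on the right involves distinct primes of total degree at most $n$. So \eqref{eq:CRT} applies, and the averages factor over the blocks. By \eqref{eq:block} and the Bonferroni inequalities for independent events of probabilities $\omega(P)$, we have $\Ex U_j\ge v$. Also $\Ex S_{j,s_j+1}\le\kappa^{s_j+1}/(s_j+1)!$. Hence \eqref{eq:tail} gives
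\[ \Ex\prod_jI_j\ \ge\ \Bigl(1-\sum_j\frac{\Ex S_{j,s_j+1}}{\Ex U_j}\Bigr)\prod_j\Ex U_j\ \ge\ \frac{v^J}2\ \ge\ n^{-C} \]
for a suitable $C$. The left side is the proportion in the statement.
\end{proof}

\section{Residue degrees}\label{sec:degrees}

We now assemble the three factors.

\begin{theorem}\label{thm:degrees}
Let $Y\subset\kb$ be a finite set which does not contain all of $k$, and let $m\ge1$. There is $\varphi\in k[T]$ with $\varphi'\ne0$ such that
\[ m\mid[k(x):k(\varphi(x))]\qquad\text{for all }x\in\kb\text{ with }\varphi(x)\in Y. \]
\end{theorem}

The hypothesis on $Y$ is necessary when $m>1$, because $\varphi$ maps $k$ into itself. We first treat the essential case.

\begin{proposition}\label{prop:prime}
Let $\ell\ne p$ be a prime. Let $Y$ be as in Theorem \ref{thm:degrees}, and suppose that $\mu_\ell\subset k(y)$ for all $y\in Y$. Then there is a non-constant $\varphi\in k[T]$ such that $\ell\mid[k(x):k(\varphi(x))]$ whenever $\varphi(x)\in Y$.
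\end{proposition}

\begin{proof}
We may assume that $Y$ is non-empty and stable under $\Fr$. Put $f=\prod_{y\in Y}(T-y)\in k[T]$ and $\kappa=|Y|$, and take $c,C$ from Proposition \ref{prop:sieve}. We use the notation of \S\ref{sec:monoid} with $a=\max_{y\in Y}v_\ell(\deg y)$. Let $w$ be given by Proposition \ref{prop:few} with $\eta=c/(4\kappa)$. Finally let $n$ be large in terms of all these data.

\emph{The choice of $g$.}
Let $z\in\kb$ have degree $e\le\kappa n$, and let $y\in Y$. The proportion of monic $g$ of degree $n$ with $g(z)=y$ is at most $q^{-\min\{e,n\}}\le q^{-e/\kappa}$. Call $z$ \emph{exceptional} if its degree $e$ is admissible, $cn<e\le\kappa n$, and $z\notin\mathcal O_e$. By Proposition \ref{prop:orbit} with $\varepsilon=1/(2\kappa)$, the proportion of $g$ for which $f\circ g$ has an exceptional root is at most
\[ \sum_{cn<e\le\kappa n}\kappa\,q^{e/(2\kappa)}q^{-e/\kappa}\le\kappa^2n\,q^{-cn/(2\kappa)}<n^{-C}. \]
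By Proposition \ref{prop:sieve} we can therefore choose $g$ so that all roots of $f\circ g$ have degree greater than $cn$ and none is exceptional. Consider
\[ R=\{z\in\kb\mid g(z)\in Y,\ \ell\nmid[k(z):k(g(z))]\}. \]
If $z\in R$ has degree $e$, then $e$ is admissible, $cn<e\le\kappa n$ and $\mu_\ell\subset k_e$. Hence $z\in\mathcal O_e$. Since $f\circ g$ has degree $\kappa n$, the set $R$ consists of at most $\kappa/c$ Frobenius orbits. Let $z_1,\dots,z_s$ represent them, and put $e_i=\deg z_i$.

\emph{The choice of $\sigma$.}
The least common multiple $e_*$ of the $e_i$ is admissible. Choose $\tau$ uniformly at random in the group of permutations of $k_{e_*}$ induced by $\Gamma$. Then $\tau^{-1}(z_i)$ is uniformly distributed in $\mathcal O_{e_i}$. So it lies in $w(k_{e_i})$ with probability at most
\[ |w(k_{e_i})|/|\mathcal O_{e_i}|\le2\eta. \]
As $2\eta s\le1/2$, there is $\sigma\in\Gamma$ with $z_i\notin\sigma(w(k_{e_i}))$ for all $i$. Since $\sigma\circ w$ commutes with $\Fr$, we have
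\begin{equation}\label{eq:omitted}
z\notin\sigma\bigl(w(k(z))\bigr)\qquad\text{for all }z\in R.
\end{equation}

\emph{The composite.}
Put $\varphi=g\circ\sigma\circ w$. Suppose that $\varphi(x)=y\in Y$ and $\ell\nmid[k(x):k(y)]$. Then $x\in k^{(a)}$, and $z=\sigma(w(x))$ belongs to $R$. Write $\sigma\circ w$ as a composite of copies of $T^\ell$ and elements of $\Gamma$. Let
\[ x=x_0,\ x_1,\ \dots,\ x_b=z \]
be the successive images of $x$. Each $k(x_i)$ lies between $k(y)$ and $k(x)$. If the step from $x_i$ to $x_{i+1}$ is given by an element of $\Gamma$, then $k(x_i)=k(x_{i+1})$ by \eqref{eq:degree}. If $x_{i+1}=x_i^\ell$, then $[k(x_i):k(x_{i+1})]$ is $1$ or $\ell$, because $\mu_\ell\subset k(y)$. This degree divides $[k(x):k(y)]$, so it is $1$. Hence $x\in k(z)$, which contradicts \eqref{eq:omitted}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degrees}]
It suffices to find a non-constant $\varphi$ with the divisibility property. Indeed, if $\varphi(T)=\varphi_1(T^p)$, then $\varphi_1$ has the same property, since $k(x^p)=k(x)$. We use induction on $m$. For $m=1$ take $\varphi=T$.

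Suppose that $m=m_1m_2$ with $m_1,m_2>1$. Take $\varphi_1$ for the pair $(Y,m_1)$. The set $\varphi_1^{-1}(Y)$ is disjoint from $k$, so we can take $\varphi_2$ for the pair $(\varphi_1^{-1}(Y),m_2)$. Then $\varphi_1\circ\varphi_2$ works.

Suppose that $m=p$. Choose $b\in k\setminus Y$ and $e$ with $Y\subset k_e$, and put $\varphi=T^Q-T+b$. If $\varphi(x)=y\in Y$, then $x^{Q^j}=x+j(y-b)$ for all $j\ge0$. Hence $[k_e(x):k_e]=p$, and this degree divides $[k(x):k(y)]$.

Finally let $m=\ell\ne p$ be prime. If $\ell=2$, Proposition \ref{prop:prime} applies directly. Otherwise take $\varphi_1$ for the pair $(Y,\ell-1)$. The elements of $\varphi_1^{-1}(Y)$ have degree divisible by $\ell-1$, so this set satisfies the hypotheses of Proposition \ref{prop:prime}. If $\varphi_2$ is the polynomial given by that proposition, then $\varphi_1\circ\varphi_2$ works.
\end{proof}

\begin{corollary}\label{cor:local}
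Let $S$ be a finite set of places of $K=k(t)$ and let $m$ be prime to $p$. There is a substitution $K'/K$ such that $m\mid[K'_{v'}:K_v]$ for every $v\in S$ and every place $v'$ of $K'$ above $v$.
\end{corollary}

\begin{proof}
First put $t=s^m$. This gives ramification index $m$ above $t=0$ and $t=\infty$. Let $Y\subset\kb^*$ be the set of values of $s$ lying above the other places of $S$. Then put $s=\varphi(u)$, with $\varphi$ as in Theorem \ref{thm:degrees}.
\end{proof}

\section{Embedding problems and the end of proof}\label{sec:end}

All extensions of $K=k(t)$ are now taken inside a fixed separable closure. A substitution of a substitution is again a substitution.

\subsection{Linear disjointness}

We have little control of the monodromy of the polynomials of \S\ref{sec:degrees}. A preliminary substitution makes such control unnecessary.

\begin{lemma}\label{lem:disjoint}
Let $L/K$ be a finite Galois extension and $r$ a prime not dividing $p[L:K]$. Let $K_1=k(u_1)$ with $t=(u_1^r+1)^r$. Then every substitution $k(u)$ of $K_1$ is linearly disjoint from $L\kb$ over $K$.
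\end{lemma}

\begin{proof}
Let $F=L\kb\cap\kb(u)$ and $d=[F:\kb(t)]$. It suffices to show that $d=1$. Put $s=u_1^r+1$. By L\"uroth's theorem, the fields $F\subset F(s)\subset F(u_1)$ all have genus zero.

The degree and the ramification indices of $F/\kb(t)$ divide $[L:K]$, so they are prime to $r$. Hence $F(s)=F(t^{1/r})$ is cyclic of degree $r$ over $F$, and it is ramified exactly at the zeros and poles of $t$. By the Riemann--Hurwitz formula there are exactly two such places. So $t$ has one zero and one pole in $F$. It follows that $F=\kb(z)$ with $t=z^d$, and $p\nmid d$ by separability.

The same argument applies to $F(u_1)/F(s)$, which is obtained by extracting an $r$-th root of $s-1$. It shows that $s-1$ has only one zero in $F(s)$. But $F(s)/\kb(s)$ has degree $d$ and is given by $z^d=s^r$, so it is unramified above $s=1$. Therefore $d=1$.
\end{proof}

\subsection{A tower of cohomological dimension at most one}

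The next argument is the one Serre uses for cyclotomic fields \cite[Chapter II, \S3.3]{Serre}. Corollary \ref{cor:local} provides the required growth of local degrees.

\begin{proposition}\label{prop:tower}
Every substitution $K_1/K$ extends to a tower of substitutions $K\subset K_1\subset K_2\subset\cdots$ whose union $\Omega$ satisfies $\cd(\Gal_\Omega)\le1$.
\end{proposition}

\begin{proof}
Let $m_i$ be the largest divisor of $i!$ prime to $p$. Construct $K_{i+1}/K_i$ by Corollary \ref{cor:local}, applied to $m_i$ and to the places of $K_i$ lying above places of $K$ of degree at most $i$.

In characteristic $p$ one always has $\cd_p\le1$. To obtain $\cd_\ell\le1$ for all $\ell\ne p$, it suffices to show that $\Br(F)$ has no torsion prime to $p$ for every finite separable $F/\Omega$. For both facts see \cite[Chapter II, \S\S2.2--2.3]{Serre}.

Let $\alpha\in\Br(F)$ be killed by an integer $m$ prime to $p$. It comes from a class $\alpha_0\in\Br(F_0)[m]$, for some finite extension $F_0/K$ inside $F$. Let $S$ be the finite set of places of $F_0$ at which $\alpha_0$ has non-zero invariant. For large $i$, each place of $F_0K_{i+1}$ above $S$ has local degree over $K$ divisible by $m_i$. The local degrees of $F_0/K$ are bounded, so for large $i$ its local degree over $F_0$ is divisible by $m$.

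Restriction multiplies local invariants by local degrees. Hence all local invariants of $\alpha_0$ vanish over $F_0K_{i+1}$. By the Hasse principle for the Brauer group of a global field \cite[Chapter VIII, \S1]{NSW}, the class $\alpha_0$ vanishes over $F_0K_{i+1}\subset F$. Thus $\alpha=0$.
\end{proof}

\subsection{Proof of the main result}

We pass from weak to proper solutions by a standard twisting argument. It uses Ikeda's theorem: over a Hilbertian field, such as $k(t)$, every split finite embedding problem with abelian kernel has a proper solution \cite[Proposition 16.4.5]{FJ}.

\begin{lemma}\label{lem:twist}
Let $(\rho,\pi)$ be an embedding problem over $K$ with abelian kernel $M$, and suppose that it has a weak solution over $K$. Then it has a proper solution over $K$ whose solution field has the same constant field as the fixed field of $\ker\rho$.
\end{lemma}

\begin{proof}
Let $\psi$ be a weak solution with solution field $L_1$, and let $L_2/L_1$ be the constant field extension of degree $|M|$. Then $L_2/K$ is Galois. The map $\psi$ factors through $\Delta=\Gal(L_2/K)$, which thus acts on $M$ by conjugation. Ikeda's theorem gives a surjection $\Gal_K\to M\rtimes\Delta$ lifting the restriction map to $\Delta$. Let $\psi'$ be its composite with the homomorphism
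\[ M\rtimes\Delta\to E,\qquad(x,\delta)\mapsto x\,\psi(\delta). \]
Then $\pi\circ\psi'=\rho$ and $\psi'(\Gal_{L_2})=\psi'(\Gal_{L_1})=M$. In particular $\psi'$ is proper.

The group $M/\psi'(\Gal_{L_1\kb})$ is a quotient of $\Gal(L_1\kb/L_1)\cong\widehat{\mathbb Z}$ of order dividing $|M|$. So $\Gal_{L_2}$ maps trivially to it. Since $\Gal_{L_2}$ also maps onto it, this group is trivial. Hence $M\subset\psi'(\Gal_{K\kb})$, and
\[ [E:\psi'(\Gal_{K\kb})]=[G:\rho(\Gal_{K\kb})]. \]
These indices are the degrees over $k$ of the two constant fields.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embedding}]
(1) Take $K_1$ from Lemma \ref{lem:disjoint} and $\Omega=\bigcup K_i$ from Proposition \ref{prop:tower}. For a profinite group of cohomological dimension at most one, continuous homomorphisms lift along surjections of finite groups \cite[Chapter I, \S5.9]{Serre}. So there is a weak solution $\psi$ over $\Omega$.

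Choose a finite Galois extension $F/K$ containing $L$ such that $\psi$ factors through $\Gal(F\Omega/\Omega)$. For large $i$ we have $F\cap\Omega\subset K_i$, and then
\[ \Gal(FK_i/K_i)\cong\Gal(F/F\cap\Omega)\cong\Gal(F\Omega/\Omega), \]
compatibly with restriction to $L$. Hence $\psi$ extends to a weak solution over $K'=K_i$. This substitution is linearly disjoint from $L\kb$ by Lemma \ref{lem:disjoint}.

(2) We use induction on the order of $A=\ker\pi$, the case $A=1$ being trivial. Let $M$ be the last non-trivial term of the derived series of $A$. It is abelian and normal in $E$. By induction there is a substitution $K'/K$, linearly disjoint from $L\kb$, with a proper solution
\[ \rho'\colon\Gal_{K'}\to E/M \]
of the problem $(\rho,E/M\to G)$, whose solution field $L'$ has the same constant field as $L$.

Apply (1) to the problem $(\rho',E\to E/M)$ over the rational function field $K'$. We obtain a weak solution over a substitution $K''/K'$ linearly disjoint from $L'\kb/K'$. By this disjointness, $\rho'$ remains surjective on $\Gal_{K''}$, and $L'K''$ has the same constant field as $L'$. Lemma \ref{lem:twist}, applied over $K''$, now gives a proper solution whose solution field has this same constant field. It also solves the original problem over $K''$. Finally, since $L\subset L'$, the extension $K''/K$ is linearly disjoint from $L\kb/K$.
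\end{proof}

\subsection{Examples}

A quotient of a (regular) Galois group is again one. So Theorem \ref{thm:intro} can be restated as follows.

\begin{corollary}
Let $E$ be a finite group and $R(E)$ its largest solvable normal subgroup. Then $E$ is a Galois group over $\F_q(t)$ if and only if $E/R(E)$ is. The same holds for regular Galois groups.
\end{corollary}

A Galois extension of $\F_q(t)$ with perfect group is automatically regular, because constant field extensions are cyclic. Each known realization of a non-abelian simple group therefore gives regular realizations of an infinite family of groups over the same field.

For instance, $X^{24}+X+t$ has the Mathieu group $M_{24}$ as its Galois group over $\F_2(t)$ \cite{CMT}. Hence every finite group $E$ with $E/R(E)\cong M_{24}$ is a regular Galois group over $\F_2(t)$. By Hilbert's irreducibility theorem, it is a Galois group over every global field of characteristic two.

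For a second example, let $\ell\ge5$ be a prime modulo which $q$ is a non-zero square. By Igusa's theorem \cite{Igusa} and the Weil pairing, the projective representation on the $\ell$-torsion of an elliptic curve over $\F_q(t)$ with $j$-invariant $t$ has image $\mathrm{PSL}_2(\F_\ell)$. Hence every finite group $E$ with $E/R(E)\cong\mathrm{PSL}_2(\F_\ell)$ is a regular Galois group over $\F_q(t)$. This includes all finite Frattini covers of $\mathrm{PSL}_2(\F_\ell)$.

\end{document}
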